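\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
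\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Counting integral points in thin sets of type II]{Counting integral points in thin sets of type II:\\ periods, lines, and a recursive large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\in\Z[Y,X_1,\ldots,X_n]$ be absolutely irreducible and monic of degree $d\ge2$ in $Y$, and let $N(F,B)$ be the number of $\bx\in\Z^n\cap[-B,B]^n$ for which $F(Y,\bx)$ has an integer root. Bonolis, Pierce and Woo bounded $N(F,B)$ with exponent $n-1+1/(n+1)$ under a nondegeneracy condition. We reach the optimal exponent $n-1$ in two settings. If $d\ge4$, then $N(F,B)\ll\|F\|^\ep B^{n-1+\ep}$ unless the cover defined by $F$ is pulled back along a single linear form. If $F$ is weighted homogeneous, then $N(F,B)\ll_F B^{n-1}(\log B)^{c}$ for every $d\ge2$. The second result supplies the open cases $d=2,3$ of Serre's conjecture on thin sets in projective space over $\Q$, and so completes its proof. It rests on a large sieve inequality that we prove by induction on the prime factors of the moduli.
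\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let
\begin{equation}\label{shape}
F(Y,\bX)=Y^d+f_1(\bX)Y^{d-1}+\cdots+f_d(\bX),\qquad d\ge2,
\end{equation}
be an absolutely irreducible polynomial in $\Z[Y,X_1,\ldots,X_n]$. We study
\[
N(F,B)=\#\{\bx\in\Z^n:\ |\bx|\le B,\ F(y,\bx)=0\text{ for some }y\in\Z\},
\]
where $|\bx|=\max_i|x_i|$ and $B\ge3$. The large sieve, as used by Cohen \cite{Coh81} and Serre \cite{Ser97}, saves essentially $B^{1/2}$ over the trivial bound $B^n$. For nondegenerate $F$, Bonolis, Pierce and Woo \cite{BPW25} saved essentially $B^{n/(n+1)}$, and asked when a whole factor $B$ can be saved. For cyclic covers, our results read as follows.

\begin{thm}\label{thm_cyclic}
Let $H\in\Z[X_1,\ldots,X_n]$ be squarefree in $\Q[\bX]$ and not a polynomial in a single linear form. Put $F=Y^d-H(\bX)$.
\begin{enumerate}[(i)]
\item If $d\ge4$, then $N(F,B)\ll_{n,\deg F,\ep}\|F\|^\ep B^{n-1+\ep}$ for every $\ep>0$.
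\item If $d\ge2$ and $H$ is a form of degree divisible by $d$, then $N(F,B)\ll_F B^{n-1}(\log B)^c$ for some $c=c(F)$.
\end{enumerate}
\end{thm}

Here $\|F\|$ is the largest absolute value of a coefficient of $F$. The exponent $n-1$ cannot be lowered (\S\ref{sec_examples}). None of our results assumes nonsingularity or GRH.

\subsection{General setting}
Call $F$ \textbf{cylindrical} if, for some rational linear form $\ell$, the field $\Q(\bX)[Y]/(F)$ is generated over $\Q(\bX)$ by an element that is algebraic over $\Q(\ell(\bX))$.

\begin{thm}\label{thm_affine}
Let $F$ be absolutely irreducible, of the shape \eqref{shape}, and not cylindrical. If $d\ge4$, then for every $\ep>0$,
\[
N(F,B)\ll_{n,\deg F,\ep}\|F\|^\ep B^{n-1+\ep}.
\]
If $d\in\{2,3\}$, the same holds with $n-2+2/\sqrt d$ in place of $n-1$.
\end{thm}

Call $F$ \textbf{weighted homogeneous} if there is an integer $e\ge1$ such that each $f_i$ in \eqref{shape} is zero or a form of degree $ei$. For these polynomials we obtain the optimal exponent in all degrees.

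\begin{thm}\label{thm_homog}
Let $F$ be absolutely irreducible, of the shape \eqref{shape}, and weighted homogeneous. Then there is $c=c(F)$ such that
\[
N(F,B)\ll_F B^{n-1}(\log B)^c.
\]
\end{thm}

\subsection{Relation to previous results}\label{sec_previous}
The main theorem of \cite{BPW25} is the bound
\begin{equation}\label{BPW}
N(F,B)\ll_{n,\deg F,\ep}\|F\|^{h}B^{n-1+\frac1{n+1}+\ep},\qquad h=h(n,\deg F),
\end{equation}
for $(1,n)$-allowable $F$. This hypothesis says that the field $\Q(\bX)[Y]/(F)$ cannot be defined using fewer than $n$ rational linear forms in $\bX$. GRH is assumed unless $F$ is a polynomial in $Y^m$ with $m\ge2$. Bonolis, Santens and Woo \cite{BSW26} have since obtained the same exponent without GRH under a further genericity hypothesis.

An allowable polynomial is not cylindrical. Thus for $d\ge4$, Theorem \ref{thm_affine} deletes the term $1/(n+1)$ from \eqref{BPW}, weakens the hypothesis, and replaces $\|F\|^h$ by $\|F\|^\ep$. It also improves \eqref{BPW} when $d=3$ and $n\le5$. In \cite[Thms.~1.4, 1.5]{BPW25} the exponent $n-1$ was reached for special covers that have an intermediate cover in fewer variables.

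Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite[Thm.~1.2]{BCSSV} consider $F=F_{\rm top}+F_0$, where $F_{\rm top}$ is weighted homogeneous, of the shape \eqref{shape}, and absolutely irreducible, and $F_0$ has lower weighted degree. They prove
\begin{equation}\label{BCSSV}
N(F,B)\ll_F B^{n-2+\max(1,2/\sqrt d)}(\log B)^{O(1)}.
\end{equation}
Theorem \ref{thm_affine} dispenses with any hypothesis on the top part. The case $d\ge4$ of Theorem \ref{thm_homog} is contained in \eqref{BCSSV}, and we quote it; the new cases are $d=2,3$. In those degrees the exponent $n-1+\ep$ was known for $n=2$ \cite[\S9.7]{Ser97}, for $d=n=3$ by Broberg \cite{Bro03}, and for nonsingular cyclic covers with $n\ge10$ by Heath-Brown and Pierce \cite{HBP12}. See \cite{BPW26} for a survey.

\subsection{Relation to Serre's conjecture on thin sets}
\subsubsection{Projective setting}
Theorem \ref{thm_homog} implies the bound proposed by Serre in \cite[p.~178]{Ser97}.

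\begin{thm}\label{thm_Serre}
For every thin set $M\subset\PP^{n-1}(\Q)$ there is $c=c(M)$ such that $M$ contains $O_M(B^{n-1}(\log B)^c)$ points of height at most $B$.
\end{thm}

\begin{cor}\label{cor_DG}
An integral variety $V\subset\PP^N_\Q$ of dimension $m\ge1$ and degree at least $2$ has $O_V(B^m(\log B)^{c})$ rational points of height at most $B$, for some $c=c(V)$.
\end{cor}

The interest of the corollary is in degree three. There it replaces by a power of $\log B$ the factor $B^\ep$ in the dimension growth theorem of Salberger \cite{Sal23}. (A version with $B^\ep$ that is uniform in $V$ has been announced in \cite{HL26}. Our constant depends on $V$.)

\subsubsection{Affine setting}
One would like the exponent $n-1+\ep$ for every noncylindrical $F$. We do not prove this when $d\in\{2,3\}$ and $F$ is not weighted homogeneous. For such $F$, with $d=2$, or with $d=3$ and $n\ge6$, we do not improve on \eqref{BPW}.

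\subsection{Periods, lines, and a recursive large sieve}
We measure degeneracy by a linear space of directions, the \emph{periods} of $F$. For Theorem \ref{thm_affine} we restrict to planes on which $F$ has no period, and apply Salberger's global determinant method \cite{Sal23} together with the curve bound of \cite{BCN24}, as in \cite{BCSSV}. The new step is to count the lines on which $F$ has a polynomial root, with no information at infinity. For affine hypersurfaces, conditions at infinity were relaxed in a similar spirit in \cite{Ver24,CDHNV}.

For Theorem \ref{thm_homog} we start, as in \cite{BPW25}, from a weight $t_p(\bx)$ that records the excess of roots of $F(Y,\bx)$ modulo $p$. Put $t_q=\prod_{p\mid q}t_p$. To save a factor $B$, we need the functions $t_q$ to be almost orthogonal on $|\bx|\le B$ for moduli $q$ as large as $B$. Since $t_p$ is invariant under scalars, the Fourier transform of $t_qt_{q'}$ is exactly $\hat t_q\hat t_{q'}$ for coprime $q,q'$. Poisson summation therefore leads to a second large sieve problem. There we remove the smallest prime factor of the modulus by Cauchy's inequality, and a second Poisson summation returns us to the first problem with one prime fewer. The cost of the round trip is a sum over primes of the autocorrelation of $t_p$. We show that this autocorrelation is essentially $O(p^{-3/2})$, so the round trip produces a saving and an induction closes.

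Recursions through Poisson summation go back to Heath-Brown's quadratic large sieve \cite{HB95}. They also drive Young's large sieve for rationals ordered by height \cite{You22} and Huang's count of rational points near hypersurfaces \cite{Hua20}. Composite moduli enter the power sieve in \cite{HBP12}, and ours resemble the densely divisible moduli of \cite{Pol14}. The estimate \eqref{second} below is the second moment bound of \cite[\S5]{BPW25}, and the passage from mean squares to pointwise bounds is a principle of Xu \cite{Xu20}.

\subsection{Organization}
In \S\ref{sec_prelim} we gather counting tools, and in \S\ref{sec_periods} we study periods. Theorem \ref{thm_affine} is proved in \S\ref{sec_affine}. We construct the sieve weights in \S\ref{sec_weights} and prove the large sieve inequality in \S\ref{sec_sieve}. In \S\ref{sec_combine} we deduce Theorems \ref{thm_homog} and \ref{thm_Serre} and Corollary \ref{cor_DG}. The examples in \S\ref{sec_examples} include the deduction of Theorem \ref{thm_cyclic}.

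\section{Preliminaries}\label{sec_prelim}

By the \emph{trivial bound} we mean that a nonzero polynomial of degree at most $D$ in $n$ variables has $O_{n,D}(B^{n-1})$ integer zeros with $|\bx|\le B$, for $B\ge1$.

We use the standard theory of constructible sets. For polynomials of bounded degree, conditions such as geometric reducibility are constructible over $\Z$, and so are conditions on the dimensions of the members of a constructible family. The closures of the members of a fixed family have bounded degree. A constructible set of finite type over $\Z$ with no point in characteristic zero lies over finitely many primes.

\begin{lem}[Lang--Weil \cite{LW54}; Noether, see {\cite[\S2.1]{BPW25}}]\label{lem_LW}
Let $G$ be an absolutely irreducible polynomial of degree at most $D$ in $r$ variables. If $G$ is defined over a field with $\kappa$ elements, it has $\kappa^{r-1}+O_{r,D}(\kappa^{r-3/2})$ zeros over that field. If $G$ has integer coefficients, it stays absolutely irreducible modulo all but $O_{r,D}(\log(\|G\|+2))$ primes.
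\end{lem}

\begin{lem}[{\cite[\S9.7]{Ser97}}]\label{lem_curves}
A fixed thin subset of $\PP^1(\Q)$ has $O(T)$ points of height at most $T$. A fixed irreducible projective curve of degree at least $2$ has $O(T)$ rational points of height at most $T$.
\end{lem}

Summing over common factors, the corresponding affine cones have $O(T\log 2T)$ integer points of size at most $T$, for $T\ge1$.

\begin{thm}[{\cite{BCN24}; see also \cite[Thm.~2.2]{BCSSV}}]\label{thm_BCN}
An irreducible polynomial in $\Q[X_1,X_2]$ of degree $\delta$ has $O(\delta^2B^{1/\delta}(\log B)^{O(1)})$ integer zeros with $|\bx|\le B$. The constants are absolute.
\end{thm}

\subsection{From mean squares to pointwise bounds}
Let $\F$ range over finite fields and $\bx$ over $\F^n$. A \emph{counting function} is a $\Z$-linear combination of functions $(\F,\bx)\mapsto\#\pi^{-1}(\bx)(\F)$, where each $\pi:V\to\A^n_\Z$ is separated and of finite type. The next lemma is a form of the principle in \cite[\S3]{Xu20}.

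\begin{lem}\label{lem_weights}
For every counting function $\phi$ there are $C>0$ and a nonzero $\Phi\in\Z[\bX]$ with the following property. Let $p$ be prime, and suppose that $\sum_{\bx\in\F^n}|\phi(\F,\bx)|^2=O(|\F|^{n+w})$ as $\F$ ranges over the finite fields of characteristic $p$. Then $|\phi(\F_p,\bx)|\le Cp^{w/2}$ whenever $\Phi(\bx)\ne0$ in $\F_p$.
\end{lem}

\begin{proof}
Fix a prime $\ell$. The finitely many nonzero sheaves $R^i\pi_!\overline\Q_\ell$ involved are constructible. Hence they are lisse on $\{\Phi\ne0\}$ for some nonzero $\Phi$ divisible by $\ell$. Let $\mathcal U$ be the fibre of this open set over $\F_p$; we may assume it is nonempty. By \cite[3.3.1, 3.4.1]{Del80}, the irreducible constituents of these sheaves on $\mathcal U$ are pure. The trace formula therefore gives $\phi=\sum_im_i\operatorname{tr}\mathcal F_i$ on $\mathcal U$, where the $m_i$ are nonzero integers and the $\mathcal F_i$ are pairwise nonisomorphic, irreducible, lisse and pure. Moreover $\sum_i|m_i|\operatorname{rank}\mathcal F_i\le C$ independently of $p$. It suffices to show that the largest weight $w^*$ that occurs is at most $w$.

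Let $V_{ij}$ be the space of geometric coinvariants of $\mathcal F_i\otimes\mathcal F_j^\vee$. By the trace formula and Deligne's bound, as $r\to\infty$,
\[
p^{-r(n+w^*)}\sum_{\bx\in\mathcal U(\F_{p^r})}|\phi(\F_{p^r},\bx)|^2=\sum_{i,j}m_im_j\operatorname{Tr}(\mathrm{Fr}^r\mid V_{ij})+o(1),
\]
where $i,j$ run over the constituents of weight $w^*$. The eigenvalues on $V_{ij}$ have modulus $1$. Since $\mathcal F_i\otimes\mathcal F_j^\vee$ is semisimple, Schur's lemma shows that the eigenvalue $1$ has multiplicity $\one_{i=j}$. So the Ces\`aro means of the right side tend to $\sum m_i^2>0$, which forces $w^*\le w$.
\end{proof}

\subsection{Counting via the determinant method}
The next two lemmas use the methods of \cite{HB02} and \cite{Sal23}; the second is close to \cite[Cor.~3.4]{BCSSV}. We prove them in the form we need. Their constants depend only on $K$ and $\ep\in(0,1)$, so we may assume that $B$ is large.

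\begin{lem}\label{lem_onevar}
Let $G\in\Z[Y,T]$ be irreducible over $\Q$, with $\deg_YG\ge2$, $\deg G\le K$ and $\|G\|\le B^K$. Among the $t\in\Q$ for which $G(Y,t)$ has a rational root, there are
\begin{enumerate}[(i)]
\item $O(B^{1/2+\ep})$ integers with $|t|\le2B$;
\item $O(VB^\ep)$ numbers of height at most $V$, if $1\le V\le4B$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying the root by the leading coefficient, we may assume that $G$ is monic in $Y$. Discard the $O(1)$ zeros of its discriminant. If $G(y,t)=0$ with $t=a/b$ in lowest terms, then $b^{\deg G}y$ is an integer of size $B^{O(1)}$. Put $P=B^{1/2+\ep}$ in case (i) and $P=VB^\ep$ in case (ii). There is a set of $O(\log B)$ primes in $[P,2P]$ such that, for each $t$, one of them divides neither $b$ nor the numerator of the discriminant at $t$. Fix this prime $p$ and one of the $O(p)$ classes of $(y,t)$ modulo $p$. It suffices to show that the class contains $O(1)$ solutions.

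By Hensel's lemma, on the class $y$ is a power series over $\Z_p$ in $t-t_0\in p\Z_p$. Evaluate the $2D$ monomials $t^j,yt^j$ ($0\le j<D$) at any $2D$ solutions in the class, and multiply each row by $b^{D+\deg G}$. The determinant is an integer divisible by $p^{0+1+\cdots+(2D-1)}=p^{2D^2-D}$. Its size is $\ll_D B^{D^2+O(D)}$ in case (i) and $\ll_D V^{2D^2}B^{O(D)}$ in case (ii). It therefore vanishes once $D$ is large in terms of $K$ and $\ep$. So all solutions in the class satisfy one nontrivial equation $A_0(t)+yA_1(t)=0$ of bounded degree. As $\deg_YG\ge2$, B\'ezout's theorem completes the proof.
\end{proof}

\begin{lem}\label{lem_aux}
Let $F\in\Z[Y,X_1,X_2]$ be absolutely irreducible and of the shape \eqref{shape}, with $\deg F\le K$ and $\|F\|\le B^K$. The points counted by $N(F,B)$ lie on a plane curve over $\Q$ of degree $O(B^{1/\sqrt d+\ep})$.
\end{lem}

\begin{proof}
Zeros of $F$ with $\partial_YF=0$ lie over the discriminant curve, so we consider only the others. Let $E=\lceil B^{1/\sqrt d+\ep}\rceil$. Evaluate the $s=d\binom{E+2}2$ monomials $Y^iX_1^aX_2^b$ with $i<d$ and $a+b\le E$ at any $s$ such integer zeros with $|\bx|\le B$. Suppose the determinant $\mathcal D$ is nonzero. Since $|y|\le B^{O(1)}$ and $a+b$ has mean $2E/3$,
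\begin{equation}\label{detupper}
\log|\mathcal D|\le\tfrac23sE\log B+O(s\log B).
\end{equation}

Let $p\le E$ be a prime modulo which $F$ is absolutely irreducible. Let $s_p$ be the number of rows with $p\nmid\partial_YF$, and sort these rows into at most $p^2+O(p^{3/2})$ classes modulo $p$. On each class every monomial is a power series over $\Z_p$ in $\bx-\bx_0\in p\Z_p^2$. So a class with $\sigma$ rows contributes to $v_p(\mathcal D)$ at least the sum of the degrees of the first $\sigma$ monomials in two variables, which is $\frac{2\sqrt2}3\sigma^{3/2}+O(\sigma)$. By Laplace expansion and convexity,
\[
v_p(\mathcal D)\ge\tfrac{2\sqrt2}3\,s_p^{3/2}\bigl(p^{-1}-O(p^{-3/2})\bigr)-O(s),
\qquad s_p^{3/2}\ge s^{3/2}-\tfrac32s^{1/2}(s-s_p).
\]
Only $O(\log B)$ primes are excluded by Lemma \ref{lem_LW}, and each row is omitted at $O(\log B)$ primes. Over any such set of primes, $\sum(\log p)/p\ll\log\log B$. Summing over $p$ and using $s\ge dE^2/2$ gives
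\[
\log|\mathcal D|\ge\tfrac23\sqrt d\,sE\log E-O(sE\log\log B),
\]
contrary to \eqref{detupper}. Hence a nonzero rational combination $g$ of the monomials vanishes at all the zeros considered. As $\deg_Yg<d$, the resultant $\operatorname{Res}_Y(F,g)$ is nonzero, and it has degree $O(E)$.
\end{proof}

\subsection{Biased quadratic characters}
The last tool is Linnik's classical application of the large sieve.

\begin{lem}\label{lem_Linnik}
Let $A,C\ge1$ and let $B$ be large in terms of $C$. Let $(\log B)^A\le T\le B$, and let $\cJ$ be the set of primes in $(T,\sqrt2T]$. At most $B^{O_C(1/A)}$ squarefree integers $D$ with $|D|\le B^C$ satisfy $\bigl|\sum_{p\in\cJ}(\frac Dp)\bigr|\ge|\cJ|/3$.
\end{lem}

\begin{proof}
Let $m$ be least with $T^m\ge16B^{2C}$, so that $m\log T\ll_C\log B$. The $D$ correspond to distinct primitive characters of conductor at most $4B^C$. The multiplicative large sieve \cite[Thm.~7.13]{IK04}, applied to the $m$th power of the sum over $\cJ$, gives
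\[
\sum_D\Bigl|\sum_{p\in\cJ}\Bigl(\frac Dp\Bigr)\Bigr|^{2m}\le2(2T)^m\,m!\,|\cJ|^m.
\]
So the number in question is at most $2(18mT/|\cJ|)^m\le(\log B)^{2m}\le T^{2m/A}$.
\end{proof}

\section{Periods and their key properties}\label{sec_periods}

Let $F\in\C[Y,\bX]$ be irreducible and of the shape \eqref{shape}, and let $y$ be the class of $Y$ in the field $\C(\bX)[Y]/(F)$. For $\bv\in\C^n$ the derivation $\partial_\bv=\sum v_i\partial/\partial X_i$ extends uniquely to this field. We call $\bv$ a \textbf{period} of $F$ if $\partial_\bv^my=0$ for some $m$. The derivations commute, so the periods form a linear space $\Lambda(F)$. If $F$ has rational coefficients, then $\Lambda(F)$ is stable under $\operatorname{Aut}(\C)$, and so is defined over $\Q$.

\begin{lem}\label{lem_periods}
Let $K\in\{\Q,\C\}$ contain the coefficients of $F$. Let $L=K(\bX)(y)$, and let $L_0$ be the algebraic closure of $K(X_{r+1},\ldots,X_n)$ in $L$. Then
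\[
\be_1,\ldots,\be_r\in\Lambda(F)\iff y\in L_0[X_1,\ldots,X_r]\iff L=L_0(X_1,\ldots,X_r).
\]
In particular, $F\in\Z[Y,\bX]$ is cylindrical if and only if $\dim\Lambda(F)\ge n-1$.
\end{lem}

\begin{proof}
Differentiating minimal polynomials shows that $L_0$ is the common kernel of $\partial_{\be_1},\ldots,\partial_{\be_r}$ on $L$. Suppose all derivatives of $z\in L$ of order $m+1$ in these directions vanish. Then those of order $m$ lie in $L_0$, and those of order $m$ of $z-\sum_{|\alpha|=m}(\partial^\alpha z)\bX^\alpha/\alpha!$ vanish. By induction $z\in L_0[X_1,\ldots,X_r]$. This gives the first equivalence. The second holds because $y$ is integral over the integrally closed ring $L_0[X_1,\ldots,X_r]$.
\end{proof}

Let $b_F\in\C[\bX]$ be the product of the irreducible polynomials, up to scalars, that ramify in $\C(\bX)(y)$. Note that a polynomial root of $F(Y,\bz+T\bv)$ has degree at most $\deg F$ in $T$. The existence of such a root is therefore a constructible condition.

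\begin{lem}\label{lem_criteria}
For $\bv\ne\bo$ the following are equivalent:
\begin{enumerate}[(a)]
\item $\bv\in\Lambda(F)$;
\item $F(Y,\bz+T\bv)$ has a root in $\C[T]$ for a Zariski dense set of $\bz\in\C^n$;
\item $\partial_\bv b_F=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\bv=\be_1$, put $K'=\C(X_2,\ldots,X_n)$, and use Lemma \ref{lem_periods} with $r=1$. By constructibility, (b) says that $F$ has a root in $\overline{K'}[X_1]$. This follows from (a). Conversely, such a root is the image of $y$ under an embedding of $L$ that commutes with $\partial_{\be_1}$, so it gives (a).

Condition (c) says that $L/K'(X_1)$ is unramified at every finite place. The affine line is geometrically simply connected in characteristic zero, so this is equivalent to $L=L_0(X_1)$.
\end{proof}

\subsection{Restriction to planes}

\begin{lem}\label{lem_planes}
Suppose $\dim\Lambda(F)\le n-2$. There is a nonzero polynomial $E(\bz,\bv_1,\bv_2)$ of degree $O_{n,\deg F}(1)$ such that, whenever $E\ne0$, the polynomial $F(Y,\bz+T_1\bv_1+T_2\bv_2)$ is irreducible over $\C$ and has no nonzero period.
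\end{lem}

\begin{proof}
By Lemma \ref{lem_criteria}(b), the triples for which the conclusion fails form a member of a constructible family depending only on $n$ and $\deg F$. It suffices to show that they are not dense. The restriction to a general plane $\Pi$ is irreducible by Bertini's theorem. Suppose that it has a nonzero period.

A component of the reduced discriminant hypersurface ramifies exactly when a small loop around it, at a smooth point of that hypersurface, permutes the roots of $F$ nontrivially. A general plane meets the hypersurface transversally at smooth points, with finitely many exceptions. So every component of $\Pi\cap\{b_F=0\}$ ramifies in the restricted cover. By Lemma \ref{lem_criteria}(c), $b_F|_\Pi$ is constant in some direction. Thus $\nabla b_F(\bz)$ and $\nabla b_F(\bz')$ are linearly dependent on the directions of $\Pi$, for all $\bz,\bz'\in\Pi$.

This last condition is closed, so it holds for every plane. Apply it to the planes through $\bz$ and $\bz'$, and put $\bv=\bz'-\bz$. We get
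\[
(\nabla b_F(\bz)\cdot\bv)\,\nabla b_F(\bz')=(\nabla b_F(\bz')\cdot\bv)\,\nabla b_F(\bz).
\]
If $\nabla b_F(\bz)\ne\bo$, the scalar on the left is nonzero for general $\bz'$. Hence all values of $\nabla b_F$ lie on one line through the origin. Lemma \ref{lem_criteria}(c) now gives $\dim\Lambda(F)\ge n-1$, a contradiction.
\end{proof}

\subsection{Removing a period}

\begin{lem}\label{lem_remove}
Let $F$ be as in Theorem \ref{thm_homog}, with $d\le3$, $n\ge3$ and $\Lambda(F)\ne0$. There is a polynomial $G$ of the same kind and the same degree in $Y$, in $n-1$ variables, such that $N(F,B)\ll_F B\,N(G,O_F(B))+B^{n-1}$.
\end{lem}

\begin{proof}
After a change of variables in $\mathrm{GL}_n(\Z)$ we have $\be_1\in\Lambda(F)$. Put $\bX'=(X_2,\ldots,X_n)$. By Lemma \ref{lem_periods}, $y=\sum_jc_jX_1^j$ with $c_j\in\Q(\bX)(y)$ algebraic over $\Q(\bX')$. Some $c_j$ lies outside $\Q(\bX)$, and it generates $\Q(\bX)(y)$ because $d$ is prime.

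The Euler derivation $\mathcal E=\sum X_i\partial/\partial X_i$ satisfies $\mathcal Ey=ey$, whence $\mathcal Ec_j=(e-j)c_j$. So the $i$th coefficient of the minimal polynomial of $c_j$ is homogeneous of degree $i(e-j)$ in $\Q(\bX')$. Multiply $c_j$ by a suitable form in $\Z[\bX']$. We obtain a generator $c$ whose minimal polynomial $G\in\Z[Y,\bX']$ is monic and weighted homogeneous. It is absolutely irreducible because $F$ is.

Write $c=R(y,\bX)/R_0(\bX)$ with integer polynomials $R,R_0$. If $F(Y,\bx)$ has an integer root and $R_0(\bx)\ne0$, then $G(Y,\bx')$ has a rational root, which must be an integer. The trivial bound handles $R_0(\bx)=0$.
\end{proof}

\section{Noncylindrical polynomials}\label{sec_affine}

The main result of this section is the planar case of Theorem \ref{thm_affine}.

\begin{prop}\label{prop_plane}
Let $F$ be as in Lemma \ref{lem_aux}, with $\Lambda(F)=0$. Put $\theta=\max(1,2/\sqrt d)$. Then $N(F,B)\ll_{K,\ep}B^{\theta+\ep}$.
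\end{prop}

\subsection{Deduction of Theorem \ref{thm_affine}}
We may assume $\|F\|\le B^{1/\ep}$, since otherwise $N(F,B)\ll B^n$ suffices. Take $E$ from Lemma \ref{lem_planes}. Choose $\bv_1,\bv_2\in\Z^n$ of size $O(1)$ such that $E(\cdot,\bv_1,\bv_2)$ is not identically zero, and put $F_\bz=F(Y,\bz+T_1\bv_1+T_2\bv_2)$. Given integers $|t_1|,|t_2|\le B$, each $\bx$ counted by $N(F,B)$ equals $\bz+t_1\bv_1+t_2\bv_2$ for one $\bz\in\Z^n$, and $|\bz|\ll B$. Hence
\[
B^2N(F,B)\ll\sum_{|\bz|\ll B}N(F_\bz,B)\ll B^{n}B^{\theta+\ep}+B^{n-1}B^2.
\]
Here we used Proposition \ref{prop_plane} where $E\ne0$, and the trivial bound for the remaining $\bz$. \qed

\subsection{Counting split lines}
Let $F$ be as in Proposition \ref{prop_plane}. Call a rational line \emph{split} if the restriction of $F$ to it has a root in $\Q[T]$. Call a complex line \emph{geometrically split} if the restriction has a root in $\C[T]$. On a rational line that is not split, every irreducible factor of the restriction has degree at least $2$ in $Y$. We use freely that factors of an integer polynomial of bounded degree and height $B^{O(1)}$ have height $B^{O(1)}$.

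By Lemma \ref{lem_criteria}(b), each direction contains only finitely many geometrically split lines. By constructibility their number is $O(1)$.

\begin{lem}\label{lem_lines}
Let $1\le V\le4B$. There are $O(VB^\ep)$ split lines $X_2=\alpha X_1+\beta$ that contain an integer point with $|\bx|\le B$ and whose slope $\alpha$ has height at most $V$.
\end{lem}

\begin{proof}
Such a line has $\alpha=a/b$ and $\beta=c/b$ with $a,b,c\in\Z$, $\gcd(a,b)=1$ and $|c|\le2BV$. By the preceding remark, the pairs $(\alpha,\beta)$ of geometrically split lines lie on a curve of degree $O(1)$. Consider an irreducible component $G(\alpha,\beta)=0$ over $\C$. We may assume it contains more than $(\deg G)^2$ of our pairs. By B\'ezout's theorem, $(\deg G)^2+1$ of them determine $G$ up to a scalar. By Cramer's rule we may then take $G$ with integer coefficients of size $B^{O(1)}$.

If $\deg_\beta G=0$, there is one slope and there are $O(1)$ lines. If $\deg_\beta G\ge2$, Lemma \ref{lem_onevar}(ii) gives the bound.

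Suppose $\deg_\beta G=1$ and $\deg G\ge2$. Homogenizing gives $cG_0(a,b)=G_1(a,b)$, with coprime integer forms $G_0,G_1$ and $\deg G_0\ge1$. Since $\gcd(a,b)=1$, the value $G_0(a,b)$ divides the resultant of $G_0$ and $G_1$, a nonzero integer of size $B^{O(1)}$. So there are $O(B^\ep)$ possible values, and each arises from $O(V)$ pairs $(a,b)$.

Finally suppose $\deg_\beta G=\deg G=1$. Then the lines pass through a rational point $\bx^*$ of height $B^{O(1)}$. Choose an integer $\xi\ne x_1^*$ of size $O(1)$ such that the line $X_1=\xi$ is not split. A split line of slope $\alpha$ through $\bx^*$ meets it in a point at which $F$ has a rational root. That is,
\[
F\bigl(Y,\xi,x_2^*+(\xi-x_1^*)T\bigr)
\]
has a rational root at $T=\alpha$. Apply Lemma \ref{lem_onevar}(ii) to the irreducible factors of this polynomial.
\end{proof}

\subsection{Proof of Proposition \ref{prop_plane}}
By Lemma \ref{lem_aux}, the points lie on curves irreducible over $\Q$ whose degrees $\delta_i$ have sum $D\ll B^{1/\sqrt d+\ep}$. We apply Theorem \ref{thm_BCN} to those with $\delta_i\ge2$, separating $\delta_i\le\log B$ from $\delta_i>\log B$. They contribute $O(B^\ep(DB^{1/2}+D^2))$.

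Lines with at most one integer point in the box contribute at most $D$. The other lines that are not split contribute $O(DB^{1/2+\ep})$, by Lemma \ref{lem_onevar}(i). Vertical split lines contribute $O(B)$. Each remaining line has slope of height in $(V/2,V]$ for some power of two $V\le4B$, and contains $O(B/V)$ points. By Lemma \ref{lem_lines} these contribute $O(B^{1+\ep}\log B)$. Since $DB^{1/2}\le D^2+B$, the proposition follows on redefining $\ep$. \qed

\section{Sieve weights: correlation bounds}\label{sec_weights}

Let $n\ge3$. Let $F$ be as in Theorem \ref{thm_homog}, with $d\le3$ and $\Lambda(F)=0$. Let $F^*$ be either a second polynomial with these properties or the polynomial $Y$. For a finite field $\F$ and $\bx\in\F^n$ put
\[
\tau(\bx)=\#\{y\in\F:F(y,\bx)=0\}-\#\{y\in\F:F^*(y,\bx)=0\},
\]
and let $\mu$ be the mean of $\tau$ on $\F^n$. We write $\tau_p,\mu_p$ when $\F=\F_p$. For a function $\phi$ on $(\Z/m\Z)^n$ we set $\hat\phi(\bu)=m^{-n}\sum_{\bx}\phi(\bx)e(-\bu\cdot\bx/m)$, and similarly on $\F^n$ with a nontrivial additive character $\psi$.

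\begin{prop}\label{prop_weights}
There are $c_0\in(0,1/3]$, a nonzero $\Phi\in\Z[\bX]$, and a cone $Z\subset\A^n$ cut out by finitely many nonconstant integer forms, with
\begin{equation}\label{Zcount}
\#\{\bu\in Z(\Z):|\bu|\le U\}\ll U\log2U\qquad(U\ge1),
\end{equation}
such that the following holds for all large $p$. Put $t_p=c_0(\tau_p-\mu_p)$ and
\[
\rho_p(\bx)=\sum_{\bu\in\F_p^n}|\hat t_p(\bu)|^2e\Bigl(\frac{\bu\cdot\bx}p\Bigr),\qquad
\rho_p^\circ(\bx)=\sum_{\bu\in\F_p^n\setminus Z(\F_p)}|\hat t_p(\bu)|^2e\Bigl(\frac{\bu\cdot\bx}p\Bigr).
\]
Then:
\begin{itemize}
\item[(W1)] $t_p(\lambda\bx)=t_p(\bx)$ for $\lambda\in\F_p^\times$, $|t_p|\le1$, and $|t_p(\bo)|=c_0|\mu_p|\le p^{-1/2}$;
\item[(W2)] $\hat t_p(\bo)=0$, and $|\hat t_p(\bu)|\le1/p$ for all $\bu$;
\item[(W3)] $|\rho_p(\bx)|$ and $|\rho_p^\circ(\bx)|$ are at most $1$ for $\bx=\bo$, and at most $1/p$ for $\bx\ne\bo$;
\item[(W4)] $|\rho_p^\circ(\bx)|\le p^{-3/2}$ if $\Phi(\bx)\ne0$ in $\F_p$.
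\end{itemize}
\end{prop}

\begin{proof}
It suffices to prove the bounds for $t=\tau-\mu$ up to constants, and then take $c_0$ small. We work over any finite field $\F$ of large characteristic, with $\kappa$ elements.

By weighted homogeneity, $\tau$ is invariant under scalars and $\tau(\bo)=0$. By Lemma \ref{lem_LW}, $\mu\ll\kappa^{-1/2}$. This gives (W1). The transform $\hat t$ is also invariant under scalars, and $\hat t(\bo)=0$. Summing it over the multiples of $\bu\ne\bo$ gives
\begin{equation}\label{radon}
(\kappa-1)\hat t(\bu)=\kappa^{1-n}\sum_{\bu\cdot\bx=0}t(\bx),
\end{equation}
and (W2) follows.

\emph{Lines.} A reducible monic polynomial of degree at most $3$ has a root. So by Lemma \ref{lem_criteria}(b), for each complex $\bv\ne\bo$ the set
\[
R_\bv=\{\bz:\ F(Y,\bz+T\bv)\text{ or }F^*(Y,\bz+T\bv)\text{ is geometrically reducible}\}
\]
has dimension less than $n$. By constructibility the same holds for all $\bv\ne\bo$ in large characteristic, and $\#R_\bv(\F)\ll\kappa^{n-1}$ uniformly. For $\bz\notin R_\bv$, Lemma \ref{lem_LW} gives $\sum_\lambda t(\bz+\lambda\bv)\ll\kappa^{1/2}$. By Parseval's identity,
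\begin{equation}\label{second}
\sum_{\bu\cdot\bv=0}|\hat t(\bu)|^2=\kappa^{-n}\sum_{\bz}\Bigl|\kappa^{-1}\sum_{\lambda\in\F}t(\bz+\lambda\bv)\Bigr|^2\ll\kappa^{-1}.
\end{equation}
If $\Omega\subset\F^n$ is invariant under $\F^\times$, averaging over scalars gives
\[
\sum_{\bu\in\Omega}|\hat t(\bu)|^2\psi(\bu\cdot\bv)=\sum_{\substack{\bu\in\Omega\\ \bu\cdot\bv=0}}|\hat t(\bu)|^2-\frac1{\kappa-1}\sum_{\substack{\bu\in\Omega\\ \bu\cdot\bv\ne0}}|\hat t(\bu)|^2\ll\kappa^{-1},
\]
since $\sum_\bu|\hat t(\bu)|^2\ll1$. This proves (W3) for any choice of the cone $Z$.

\emph{Hyperplanes.} Let $Z'\subset\PP^{n-1}_\Q$ be the constructible set of $[\bu]$ for which $F$ or $F^*$ becomes geometrically reducible on the hyperplane $\bu^\perp$. If such a hyperplane contains $\bv\ne\bo$, then it lies in $R_\bv$. So only finitely many of them contain $\bv$. In other words, $Z'$ meets every hyperplane of $\PP^{n-1}$ in a finite set. Since $n\ge3$, the closure of $Z'$ is a finite union of points and of curves that are not lines. Let $Z$ be the cone over this closure, including the origin. Then \eqref{Zcount} follows from Lemma \ref{lem_curves}.

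In large characteristic, both restrictions are absolutely irreducible for all $\bu\notin Z(\F)$. So \eqref{radon} and Lemma \ref{lem_LW} give $\hat t(\bu)\ll\kappa^{-3/2}$ for these $\bu$. Defining $\rho^\circ$ over $\F$ from $t$ as in the statement, we obtain
\[
\kappa^{-n}\sum_\bx|\rho^\circ(\bx)|^2=\sum_{\bu\notin Z(\F)}|\hat t(\bu)|^4\ll\kappa^{-3}.
\]
On the other hand $\hat t=\hat\tau$ away from $\bo$. Summing over the multiples of each $\bu$ gives
\[
\kappa^{2n}\rho^\circ(\bx)=\sum_{\substack{[\bu]\in\PP^{n-1}(\F)\\ \bu\notin Z(\F)}}\ \sum_{\bz,\bz'\in\F^n}\tau(\bz)\tau(\bz')\bigl(\kappa\one_{\bu\cdot(\bx-\bz+\bz')=0}-1\bigr).
\]
This is a counting function. Lemma \ref{lem_weights} with $w=4n-3$ gives (W4).
\end{proof}

\section{The recursive large sieve}\label{sec_sieve}

In this section $n\ge3$, and the $t_p$ are any real functions that satisfy (W1)--(W4) for all large $p$, with $Z$ satisfying \eqref{Zcount}. They are even, so $\hat t_p$ is real. For squarefree $q$ we define $t_q$ and $\rho_q$ as products over $p\mid q$.

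\subsection{Choice of the moduli}\label{sec_moduli}
Let $B_0$ be large, let $\cL=\log B_0$, and let $A\ge1$. Put
\[
P_1=\cL^A,\qquad P_{i+1}=P_i^{13/12},\qquad \cP_i=\{p:P_i<p\le P_{i+1}\}.
\]
We use only indices $i$ with $P_i\le B_0$; there are $O(\log\cL)$ of them. For a set $I$ of indices, let $\cQ_I$ be the set of products $\prod_{i\in I}p_i$ with $p_i\in\cP_i$. Put $\cQ_I(Q)=\cQ_I\cap(Q,2Q]$, and
\[
\Theta_I=\max_{i\in I}\ P_i^2\prod_{i'\in I,\ i'<i}P_{i'}^{-1/6},\qquad\Theta_\emptyset=0.
\]
Directly from the definition,
\begin{equation}\label{Theta}
\Theta_{\{1,\ldots,l\}}=P_1^2,\qquad\Theta_{I'}\le\Theta_I\prod_{i\in I\setminus I'}P_i^{1/6}\quad(I'\subset I).
\end{equation}
We write $f\lesssim g$ if $f\le\cL^Cg$, where $C$ depends only on $n$ and the weights. In particular $C$ does not depend on $A$, and $2^{|I|}\lesssim1$.

\begin{thm}\label{thm_sieve}
There are constants $A_0$ and $C_0$ such that, for $A\ge A_0$ and $B_0$ large,
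\[
\sum_{|\bx|\le B}\Bigl|\sum_{q\in\cQ_I(Q)}a_qt_q(\bx)\Bigr|^2\le C_02^{|I|}\max\Bigl(1,\frac{\Theta_IQ}B\Bigr)^{3/2}B^n\sum_q|a_q|^2
\]
for all $I$, all $Q>0$, all $1\le B\le B_0$, and all complex numbers $a_q$.
\end{thm}

\subsection{Preparation}
Fix an even Schwartz function $w\ge0$ on $\mathbb R^n$, with $w\ge1$ on $[-1,1]^n$ and $\hat w$ supported in $[-1,1]^n$. Let $m$ be squarefree, and for each $p\mid m$ let $\phi_p$ be a function on $\F_p^n$ that is invariant under $\F_p^\times$. Poisson summation gives
\begin{equation}\label{Poisson}
\sum_{\bx\in\Z^n}w(\bx/B)\prod_{p\mid m}\phi_p(\bx)=B^n\sum_{\bu\in\Z^n}\hat w(B\bu/m)\prod_{p\mid m}\hat\phi_p(\bu).
\end{equation}
Indeed, the Chinese remainder theorem produces the factors $\hat\phi_p(\overline{m/p}\,\bu)$, and the invariance removes the scalar $\overline{m/p}$. This step is what fails for inhomogeneous $F$.

Let $G_I(Q,B)$ be the matrix, indexed by $q,q'\in\cQ_I(Q)$, with entries
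\[
B^{-n}\sum_{\bx\in\Z^n}w(\bx/B)\,t_{qq'/(q,q')^2}(\bx),
\]
and let $\delta_I(Q,B)$ be its operator norm. For $q=\prod p_i$ and $q'=\prod p_i'$ we have
\[
t_{qq'/(q,q')^2}=\prod_{i\in I}\bigl(t_{p_i}t_{p_i'}+(1-t_{p_i}^2)\one_{p_i=p_i'}\bigr).
\]
On expanding, each term is a tensor product of positive semidefinite matrices, and one term is $t_qt_{q'}$. So $G_I(Q,B)$ is positive semidefinite, and
\begin{equation}\label{dominate}
\sum_{|\bx|\le B}\Bigl|\sum_{q\in\cQ_I(Q)}a_qt_q(\bx)\Bigr|^2\le\delta_I(Q,B)B^n\sum_q|a_q|^2.
\end{equation}
It therefore suffices to prove
\begin{equation}\label{claim}
\delta_I(Q,B)\le C_02^{|I|}\max(1,\Theta_IQ/B)^{3/2}\qquad(Q>0,\ 1\le B\le B_0).
\end{equation}

We shall twice \emph{sort by common factors}. In a matrix indexed by $\cQ_I(Q)$, keep only the entries with $(q,q')\in\cQ_J$, for a given $J\subset I$. The result is block diagonal, with one block for each $g\in\cQ_J$. That block is indexed by $\cQ_{I\setminus J}(Q/g)$ and is supported on coprime pairs. As there are $\lesssim1$ sets $J$, the norm of the matrix is $\lesssim$ the largest norm of such a block. The following lemma bounds these blocks.

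\begin{lem}\label{lem_separate}
Let $\omega$ run over a finite set. Let $z_\omega(q)$ be real numbers, and let $f_\omega$ be functions on $[1/2,8]$ with $C^2$-norm at most $m_\omega$. The matrix indexed by $\cQ_I(Q)$ with entries
\[
\one_{(q,q')=1}\sum_\omega f_\omega(qq'/Q^2)z_\omega(q)z_\omega(q')
\]
has norm $\lesssim\sup_{\|a\|_2\le1}\sum_\omega m_\omega|\sum_qa_qz_\omega(q)|^2$.
\end{lem}

\begin{proof}
We have $\one_{(q,q')=1}=\prod_{i\in I}(1-\one_{p_i=p_i'})$. Multiplying the entries of a matrix by $\one_{p_i=p_i'}$ extracts diagonal blocks and does not increase the norm. So we may drop the coprimality condition at the cost of a factor $2^{|I|}$.

After a smooth cutoff, Mellin inversion gives $f_\omega(\xi)=\int\varphi_\omega(\nu)\xi^{i\nu}\,d\nu$ for $1\le\xi\le4$, with $\varphi_\omega(\nu)\ll m_\omega/(1+\nu^2)$. In the associated bilinear form, absorb $q^{i\nu}$ and $q'^{\,i\nu}$ into the coefficients, and apply Cauchy's inequality in $\omega$.
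\end{proof}

\subsection{Initiation of the induction}
We prove \eqref{claim} by induction on $|I|$. For $I=\emptyset$ it holds with $C_0=1+\sup_{B\ge1}B^{-n}\sum_\bx w(\bx/B)$. Now let $I\ne\emptyset$, and put
\[
j=\min I,\quad P=P_j,\quad I'=I\setminus\{j\},\quad H=B/Q,\quad\cM=C_02^{|I|-1}\max(1,\Theta_I/H)^{3/2}\ge1.
\]
We must show that $\delta_I(Q,B)\le2\cM$. Group the moduli according to their prime factor $s\in\cP_j$. The diagonal blocks of $G_I(Q,B)$ are then the matrices $G_{I'}(Q/s,B)$. By induction and \eqref{Theta},
\begin{equation}\label{blocks}
\delta_{I'}(Q/s,B)\le C_02^{|I|-1}\max(1,P^{-5/6}\Theta_I/H)^{3/2}\le\cM.
\end{equation}

Suppose first that $H\le P$. As $\Theta_I\ge P^2$, the middle expression in \eqref{blocks} equals $P^{-5/4}\cM$. The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks, and there are at most $P^{13/12}$ blocks. Hence $\delta_I(Q,B)\le\cM$.

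From now on $H>P$. Let $G^{\rm off}$ be $G_I(Q,B)$ with these diagonal blocks replaced by zero. We shall prove
\begin{equation}\label{goal}
\|G^{\rm off}\|\lesssim P^{-1/4}\cM.
\end{equation}
Since $P\ge\cL^A$, this gives $\|G^{\rm off}\|\le\cM$ when $A_0$ is large. Together with \eqref{blocks}, that completes the induction.

\subsection{The first Poisson summation}
Sort $G^{\rm off}$ by common factors. It suffices to treat one block, belonging to some $J\subset I'$ and $g\in\cQ_J$. Put $Q_1=Q/g$ and $U=4Q_1^2/B\le4B_0$. By \eqref{Poisson}, the block has entries
\[
\one_{(q,q')=1}\sum_{|\bu|\le U}\hat w\Bigl(\frac{B\bu}{qq'}\Bigr)\hat t_q(\bu)\hat t_{q'}(\bu),\qquad q,q'\in\cQ_{I\setminus J}(Q_1),
\]
where $\hat t_q=\prod_{p\mid q}\hat t_p$. Since $j\notin J$, we have $q>1$ and $\hat t_q(\bo)=0$. So we may assume $U\ge1$. By Lemma \ref{lem_separate}, it suffices to bound
\[
\Sigma=\sum_{|\bu|\le U}\Bigl|\sum_qa_q\hat t_q(\bu)\Bigr|^2,\qquad\sum_q|a_q|^2\le1.
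\]
By (W2) and \eqref{Zcount}, the terms with $\bu\in Z(\Z)$ contribute $\lesssim U\sum_qq^{-2}\ll U/Q_1\le4/H$. This is acceptable for \eqref{goal}.

\subsection{Removing the smallest prime}
For the other terms write $q=sr$ with $s\in\cP_j$. At the cost of a factor $\lesssim1$, we restrict $s$ to a set $\cS=\cP_j\cap(S,2S]$ with $P\le S\le P^{13/12}$. Put
\[
\mathcal A_s(\bu)=\sum_{r\in\cQ_{I'\setminus J}(Q_1/s)}a_{sr}\hat t_r(\bu).
\]
If $\bu\notin Z(\Z)$, one of the forms defining $Z$ takes at $\bu$ a nonzero value of size $B_0^{O(1)}$. So $\bu$ reduces into $Z(\F_s)$ for only $O(\cL)$ primes $s$. Apply Cauchy's inequality separately to these primes and to the others. This gives
\[
\Bigl|\sum_{s\in\cS}\hat t_s(\bu)\mathcal A_s(\bu)\Bigr|^2\lesssim\sum_{s\in\cS}\Psi_s(\bu)|\mathcal A_s(\bu)|^2,
\]
where
\[
\Psi_s(\bu)=\hat t_s(\bu)^2+\sum_{\sigma\in\cS}\one_{\bu\notin Z(\F_\sigma)}\,\hat t_\sigma(\bu)^2.
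\]
By positivity we may now sum over all $\bu\in\Z^n$ with the weight $w(\bu/U)$. Recall that $\sum_{s,r}|a_{sr}|^2\le1$. It therefore suffices to show, for each fixed $s\in\cS$, that the matrix
\[
\Bigl(\sum_{\bu\in\Z^n}w(\bu/U)\Psi_s(\bu)\hat t_r(\bu)\hat t_{r'}(\bu)\Bigr)_{r,r'\in\cQ_{I'\setminus J}(Q_1/s)}
\]
has norm $\lesssim P^{-1/4}\cM$.

\subsection{The second Poisson summation}
Sort this matrix by common factors, and consider the block belonging to $J'\subset I'\setminus J$ and $h\in\cQ_{J'}$. Put
\[
I''=I'\setminus(J\cup J'),\qquad R=\frac{Q_1}{sh},\qquad B'=\frac{2B}{Sh}\le B_0.
\]
The block is indexed by $\cQ_{I''}(R)$, so we may assume $R\ge1/2$. Then
\begin{equation}\label{ratio}
B'/R\ge2Hg,\qquad B'\ge H.
\end{equation}
The entry at a coprime pair $r,r'$ is $\sum_\bu w(\bu/U)\Psi_s(\bu)\hat t_h(\bu)^2\hat t_r(\bu)\hat t_{r'}(\bu)$. Apply \eqref{Poisson} to the term of $\Psi_s$ indexed by $\sigma$, with the squarefree modulus $m=\sigma hrr'$. The result is
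\[
\Bigl(\frac Um\Bigr)^n\sum_{\bx\in\Z^n}\hat w\Bigl(\frac{U\bx}m\Bigr)\rho_\sigma^\circ(\bx)\rho_h(\bx)t_r(\bx)t_{r'}(\bx).
\]
The term $\hat t_s^2$ gives the same expression with $\sigma=s$ and with $\rho_s$ in place of $\rho_\sigma^\circ$. In both cases
\[
\frac mU=\frac{rr'}{R^2}\cdot\frac{\sigma B}{4s^2h},\qquad\frac{B'}{32}\le\frac{\sigma B}{4s^2h}\le\frac{B'}4.
\]
So only $|\bx|\le B'$ contribute. For these $\bx$, the function $(U/m)^n\hat w(U\bx/m)$ of $rr'/R^2$ has $C^2$-norm $O(B'^{-n})$. By Lemma \ref{lem_separate}, it remains to show that
\begin{equation}\label{final}
B'^{-n}\sum_{|\bx|\le B'}\beta(\bx)\,|\rho_h(\bx)|\,|\mathcal C(\bx)|^2\lesssim P^{-1/4}\cM,
\end{equation}
where
\[
\beta(\bx)=|\rho_s(\bx)|+\sum_{\sigma\in\cS}|\rho_\sigma^\circ(\bx)|,\qquad\mathcal C(\bx)=\sum_{r\in\cQ_{I''}(R)}c_rt_r(\bx),\qquad\sum_r|c_r|^2\le1.
\]

\subsection{Closing the induction}
By (W1) and (W3), $|\mathcal C(\bo)|^2\le\sum_r1/r\le2$ and $\beta(\bo)\ll S$. By \eqref{ratio}, the term $\bx=\bo$ in \eqref{final} is therefore $\ll SH^{-3}\le P^{-1}$.

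Let $\bx\ne\bo$. If $\Phi(\bx)\ne0$, then $O(\cL)$ primes divide $\Phi(\bx)$. Hence (W3) and (W4) give
\begin{equation}\label{beta}
\beta(\bx)\lesssim\one_{\Phi(\bx)=0}+S^{-1/2}+\sum_{\sigma\in\cS}\one_{\sigma\mid\bx},\qquad|\rho_h(\bx)|\le\sum_{h_1\mid h}\frac{h_1}h\one_{h_1\mid\bx}.
\end{equation}
For the term $\one_{\Phi(\bx)=0}$ we use the trivial bound, together with $|\rho_h|\le1$ and $|\mathcal C|^2\le2R$. It contributes $\ll R/B'\le P^{-1}$.

For the other terms, let $k\ge1$ be coprime to all elements of $\cQ_{I''}$. We claim that
\begin{equation}\label{multiples}
B'^{-n}\sum_{\substack{0<|\bx|\le B'\\ k\mid\bx}}|\mathcal C(\bx)|^2\le k^{-3/2}(Ph)^{1/4}\cM.
\end{equation}
The sum is empty if $k>B'$. Otherwise, since $\mathcal C(k\bx)=\mathcal C(\bx)$, the left side is at most $k^{-n}\delta_{I''}(R,B'/k)$ by \eqref{dominate}. By \eqref{Theta} and \eqref{ratio},
\[
\frac{\Theta_{I''}R}{B'/k}\le\frac{\Theta_I(Pgh)^{1/6}k}{Hg}\le\frac{\Theta_I}H(Ph)^{1/6}k.
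\]
The inductive hypothesis gives $\delta_{I''}(R,B'/k)\le k^{3/2}(Ph)^{1/4}\cM$. As $n\ge3$, this proves \eqref{multiples}.

Apply \eqref{multiples} with $k=h_1$ and with $k=\sigma h_1$. The remaining terms of \eqref{beta} contribute
\[
\lesssim\sum_{h_1\mid h}\frac{h_1}h\,h_1^{-3/2}(Ph)^{1/4}\Bigl(S^{-1/2}+\sum_{\sigma\in\cS}\sigma^{-3/2}\Bigr)\cM\ll P^{1/4}S^{-1/2}\cM\le P^{-1/4}\cM.
\]
This proves \eqref{final}, and with it \eqref{goal}, \eqref{claim} and Theorem \ref{thm_sieve}. \qed

\section{Combining the estimates}\label{sec_combine}

We now prove Theorem \ref{thm_homog}; all constants may depend on $F$. By \eqref{BCSSV} we may assume $d\le3$. The case $n=2$ follows from Lemma \ref{lem_curves}. By Lemma \ref{lem_remove} and induction on $n$, we may assume that $n\ge3$ and $\Lambda(F)=0$.

\subsection{Choice of the weights}
The discriminant $\Delta(\bX)$ of $F$ is a nonzero form of even degree. Write $\Delta=\Delta_0\Delta_1^2$ with integer forms $\Delta_0,\Delta_1$, where $\Delta_0$ is squarefree in $\Q[\bX]$. Let $\mathcal N$ be the set of $\bx$ counted by $N(F,B)$ with $\Delta(\bx)\ne0$. By the trivial bound it suffices to estimate $|\mathcal N|$. There are four cases:
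\begin{enumerate}[(a)]
\item $d=2$;
\item $d=3$, $\Delta_0$ is nonconstant, and $Y^2-\Delta_0$ has no nonzero period;
\item $d=3$ and $\Delta_0$ is constant;
\item $d=3$, $\Delta_0$ is nonconstant, and $Y^2-\Delta_0$ has a nonzero period.
\end{enumerate}
We apply Proposition \ref{prop_weights} with $F^*=Y^2-\Delta_0$ in case (b), and with $F^*=Y$ otherwise. Let $\bx\in\mathcal N$ and $p\nmid2\Delta(\bx)$. Modulo $p$, the polynomial $F(Y,\bx)$ has $2$ roots if $d=2$, and $2+(\frac{\Delta_0(\bx)}p)$ roots if $d=3$. Hence
\begin{equation}\label{tau}
\tau_p(\bx)=1\ \text{ in cases (a), (b)},\qquad\tau_p(\bx)=1+\Bigl(\frac{\Delta_0(\bx)}p\Bigr)\ \text{ in cases (c), (d)}.
\end{equation}

Let $A_1\ge A_0$ be a large constant, and let $B$ be large in terms of $A_1$. In \S\ref{sec_moduli} take $B_0=B$. Since $\log P_l=(13/12)^{l-1}A\log\cL$, we can choose $A\in[A_1,2A_1]$ and $l$ so that
\[
B=P_l^{13+1/24}.
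\]
Call an odd prime $p$ \emph{good} for $\bx$ if $p\nmid\Delta(\bx)$ and $\tau_p(\bx)\ge1$. Call $\bx\in\mathcal N$ \emph{regular} if at least a quarter of the primes are good for $\bx$ in every interval $(2^{m/2},2^{(m+1)/2}]$, $m\in\Z$, that is contained in $(P_1,B]$.

\subsection{Bounding the regular points}
Let $\bx$ be regular, and put $\cQ=\cQ_{\{1,\ldots,l\}}(B)$. Consider the products $r=p_1\cdots p_{l-1}$ of good primes $p_i\in(P_i,P_i^{1+1/288}]$. Since $\prod_{i<l}P_i=(P_l/P_1)^{12}$, each such $r$ satisfies
\[
P_l\le B/r,\qquad 2B/r\le2P_1^{12}P_l^{1+1/24}\le P_{l+1}.
\]
So $rp\in\cQ$ for every prime $p\in(B/r,2B/r]$, and $\gg B/(r\cL)$ of these primes are good. By regularity, the sum of $1/p_i$ over the choices for each $p_i$ exceeds a positive absolute constant. As $l\ll\log\cL$, it follows that $\gtrsim B$ elements of $\cQ$ have only good prime factors.

Only $O(B\cL/P_1)$ elements of $\cQ$ share a factor with $\Delta(\bx)$. Also $|t_p-c_0\tau_p|\le p^{-1/2}$ by (W1). Therefore
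\[
\sum_{q\in\cQ}t_q(\bx)=c_0^{\,l}\sum_{\substack{q\in\cQ\\(q,\Delta(\bx))=1}}\ \prod_{p\mid q}\tau_p(\bx)+O(B\cL P_1^{-1/2}).
\]
By \eqref{tau} the products are nonnegative, so the main term is $\gtrsim B$. It dominates the error when $A_1$ is large. Theorem \ref{thm_sieve}, with $Q=B$ and $a_q=1$, and \eqref{Theta} now give
\[
\#\{\bx\in\mathcal N\text{ regular}\}\cdot B^2\lesssim P_1^3B^{n+1}.
\]
So there are $O(B^{n-1}\cL^c)$ regular points, for some $c=c(F)$.

\subsection{Bounding the irregular points}
In cases (a), (b) and (c), every $\bx\in\mathcal N$ is regular. This follows from \eqref{tau} and the prime number theorem in progressions to a fixed modulus, since only $O(\cL)$ primes divide $\Delta(\bx)$.

Consider case (d). By Lemma \ref{lem_criteria}(c), after a change of variables in $\mathrm{GL}_n(\Z)$ made at the outset, $\Delta_0$ depends only on $\bX'=(X_2,\ldots,X_n)$. Let $\bx$ be irregular, and let $D$ be the squarefree integer for which $D\Delta_0(\bx')$ is a square. For the set $\cJ$ of primes in one of our $O(\cL)$ intervals,
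\[
\sum_{p\in\cJ}\Bigl(\frac Dp\Bigr)\le-\frac{|\cJ|}2+O(\cL)\le-\frac{|\cJ|}3.
\]
By Lemma \ref{lem_Linnik} there are $O(\cL B^{O(1/A)})$ possible values of $D$.

A squarefree form of positive even degree is not a polynomial in one linear form. So $Y^2-D\Delta_0(\bX')$ is not cylindrical, by Lemmas \ref{lem_periods} and \ref{lem_criteria}(c). Theorem \ref{thm_affine}, in $n-1\ge2$ variables, shows that each $D$ arises from $O(B^{n-3+\sqrt2+\ep})$ vectors $\bx'$.

Since $\be_1\notin\Lambda(F)$, Lemma \ref{lem_criteria}(b) shows that $F(Y,X_1,\bx')$ is irreducible for all $\bx'$ outside a fixed hypersurface. The points with $\bx'$ on that hypersurface number $O(B^{n-1})$. For each other $\bx'$ there are $O(B^{1/2+\ep})$ values of $x_1$, by Lemma \ref{lem_onevar}(i). In all, the number of irregular points is
\[
\ll B^{n-1}+B^{n-1-(3/2-\sqrt2)+3\ep+O(1/A)}.
\]
Since $\sqrt2<3/2$, this is $O(B^{n-1})$ for small $\ep$ and large $A_1$. Theorem \ref{thm_homog} is proved. \qed

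\subsection{Deduction of Theorem \ref{thm_Serre} and Corollary \ref{cor_DG}}
A thin set lies in a finite union of hypersurfaces and of sets $\pi(W(\Q))$, where $W$ is integral and $\pi:W\to\PP^{n-1}$ is dominant and generically finite of degree $d\ge2$. The trivial bound handles the hypersurfaces.

For $\pi(W(\Q))$ we follow \cite[Lemma~3]{Bro03}. Multiply a primitive element of $\Q(W)$ over $\Q(\PP^{n-1})$ by a nonconstant form that clears the denominators in its minimal polynomial. This yields an irreducible weighted homogeneous $F$ of the shape \eqref{shape}. Outside a fixed hypersurface, $F(Y,\bx)$ has an integer root for every $\bx\in\Z^n$ with $[\bx]\in\pi(W(\Q))$. If $F$ is absolutely irreducible, Theorem \ref{thm_homog} applies. If not, each rational zero of $F$ lies on two conjugate components, so $\bx$ lies on the discriminant hypersurface. This proves Theorem \ref{thm_Serre}.

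For the corollary, choose a finite linear projection $V\to\PP^m$ over $\Q$. It has degree $\deg V\ge2$ and fibres of bounded size, and it increases heights by at most a constant factor. The image of $V(\Q)$ is thin, so Theorem \ref{thm_Serre} applies with $n=m+1$. \qed

\section{Examples}\label{sec_examples}

\begin{example}[Cyclic covers]
Let $H$ and $F=Y^d-H$ be as in Theorem \ref{thm_cyclic}. Eisenstein's criterion at a factor of $H$ shows that $F$ is absolutely irreducible, and $b_F=H$ up to a scalar. By Lemmas \ref{lem_periods} and \ref{lem_criteria}(c), $F$ is not cylindrical. So Theorem \ref{thm_cyclic} follows from Theorems \ref{thm_affine} and \ref{thm_homog}.
\end{example}

\begin{example}[The exponent $n-1$ is optimal]
Let $F=Y^d-1-X_1\cdots X_n$ with $d\ge4$. The points with $x_1=0$ and Theorem \ref{thm_cyclic} give $B^{n-1}\ll N(F,B)\ll B^{n-1+\ep}$. If $d\nmid n$, the only candidate for $F_{\rm top}$ in \S\ref{sec_previous} is $Y^d$, so the hypothesis of \eqref{BCSSV} fails.
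\end{example}

\begin{example}[Cylinders must be excluded]
For $F=Y^d-X_1$ we have $N(F,B)\gg B^{n-1+1/d}$. So the hypothesis of Theorem \ref{thm_affine} cannot be dropped.
\end{example}

\begin{example}[A logarithm is needed]
Let $F=Y^2-X_1X_2$. The points with $(x_1,x_2)=(ga^2,gb^2)$ and $\gcd(a,b)=1$ give $N(F,B)\gg B^{n-1}\log B$. So Theorem \ref{thm_homog} does not hold with $c=0$ in general.
\end{example}

\end{document}
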